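\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\one{{\bf 1}}
\def\dist{{\rm dist}}
\def\cV{{\cal V}}
\def\cF{{\cal F}}
\def\cP{{\cal P}}
\def\cU{{\cal U}}
\def\pf{\noindent{\bf Proof: \ }}
\def\endpf{\hfill\vrule height6pt width6pt depth0pt\medskip}
\def\step#1{\medskip\noindent{\it #1}}

\title{The Optimal Power of $\e$ in Dimension Reduction in $L_p$, $0<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schechtman showed that, for $0<p<2$, any $k$ points of $L_p$ embed with distortion $1+\e$ into $\ell_p^n$ with $n=O(k/\e^{2+2/p})$. We extend the linear dependence on $k$ to all $0<p<\infty$ and find the best power of $1/\e$ for every $p\ne2$. It is $1$ for $p\le4$ and $2p/(p+4)$ for $p>4$. For $p>2$ our upper bound also contains a power of $\log(2/\e)$.
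\end{abstract}

\section{Introduction}

For $k\ge2$ and $0<\e\le1$, let $n_p(k,\e)$ be the least $n$ such that every $k$-point subset of real $L_p$ embeds into $\ell_p^n$ with distortion at most $1+\e$. Johnson and Lindenstrauss \cite{jl} proved that $n_2(k,\e)=O(\e^{-2}\log k)$. In $L_1$ a power of $k$ is needed \cite{bc,ln}, and this power tends to $1$ as $\e\to0$ \cite{acnn}. On the other side, Ball's argument \cite{b}, which works for all $p>0$, gives an isometric embedding with $n=\binom k2$. Newman and Rabinovich \cite{nr} deduced from \cite{bss} that $n_1(k,\e)=O(k/\e^2)$, and Schechtman \cite{sc} obtained $n_p(k,\e)=O(k/\e^{2+2/p})$ for $0<p<2$.

Recent theorems on $k$-dimensional subspaces lower the last bound to $O(k/\e^2)$ for $1\le p<2$ \cite{rr2,dk1} and to $O(k\e^{-2/p}\log^{1/p}(2/\e))$ for $p<1$ \cite{dk2}. For $p>2$ the right order for subspaces is $k^{p/2}$ (see \cite{pt}), so they give no linear bound. It was also shown recently \cite{oa} that $n_p(k,\e)=k^{o(1)}$ when $1<p<\infty$ and $\e$ is {\em fixed}, while isometric embeddings require order $k^2$ if $p\ne2$.

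Here we find the best power of $\e$ in a bound which is linear in $k$. Put
\[
\alpha=\alpha(p)=\max\Big\{1,\frac{2p}{p+4}\Big\}.
\]
We show (Theorem \ref{thm:main}) that
\[
n_p(k,\e)\le \frac{Ck}{p\e}\quad(0<p\le2),\qquad
n_p(k,\e)\le K(p)\frac{k}{\e^{\alpha}}\log^{K(p)}\frac2\e\quad(2<p<\infty).
\]
For $p\neq 2$ the exponent $\alpha$ cannot be lowered (Theorem \ref{thm:lower}). In fact, for every fixed $p\ne2$ and $a>0$, the two theorems and Ball's bound give
\[
n_p(k,k^{-a})=k^{\min\{1+a\alpha,\,2\}+o(1)}.\]
Thus the problem has a transition at $p=4$. For $0<p<1$ we get the exact order of $n_p(k,\e)$, namely $\min\{k/\e,k^2\}$, for all $k$ and $\e$. Two gaps remain. For $p>2$ our bounds differ by a factor $\e^{-o(1)}$. For $p\ge1$ the lower bounds require $\e$ to be below a negative power of $\log k$; by \cite{oa} some restriction on $\e$ is necessary when $p>1$.

We remove coordinates by repeated partial colorings, as in \cite{rr1,rr2}. The rate $1/\e$ has a precedent in graph sketching \cite{ack}. For $p\le2$ we follow \cite{sc} in passing each coordinate through a Euclidean snowflake. For $p>2$ the main new step is to perturb some of the coordinates so as to cancel the leading error made by reweighting the others.

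Logarithms are to base $2$. Unless stated otherwise, $c,C$ are positive constants depending only on $p$, which may change from line to line. For $p>2$ we write $J(a)=|a|^{p-2}a$. Products and functions of vectors are taken coordinatewise.

\section{The main result}

Three known theorems will be needed. Let $\gamma_H$ be the standard Gaussian measure on a Euclidean space $H$. The first theorem is stated in \cite{r} with coordinates $\pm1$; the form below follows by a change of sign.

\begin{thm}[Rothvoss \cite{r}]\label{thm:pc}
There is an absolute constant $c_0>0$ with the following property. Let $H\subset\R^m$ have codimension at most $c_0m$, and let $K\subset H$ be closed, convex and symmetric with $\gamma_H(K)\ge e^{-c_0m}$. Then some $\chi\in K\cap[-1,1]^m$ has at least $c_0m$ coordinates equal to $-1$.
\end{thm}

\begin{thm}[Royen \cite{roy}]\label{thm:gci}
For countably many closed symmetric convex sets $K_i\subset H$ one has $\gamma_H(\bigcap K_i)\ge\prod\gamma_H(K_i)$.
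\end{thm}

\begin{thm}[Marcus, Spielman and Srivastava \cite{mss}]\label{thm:mss}
If $\sum u_iu_i^T\preceq{\rm Id}$ and $\|u_i\|_2^2\le\delta$ for all $i$, then the sum can be split into two parts, each of norm at most $(2^{-1/2}+\sqrt\delta)^2$.
\end{thm}

The next lemma is a weighted version of the ball growing construction of spanners \cite{a,ps}, run on a hierarchy of nets.

\begin{lm}\label{lm:span}
Let $(X,d)$ be a metric space with $k$ points and let $L\ge3$ be an integer. There are a family of edges $e$ on $X$ with integer labels $\ell(e)\ge1$, and sets $\cP_j$, $j\in\mathbb Z$, of pairs of points at distance at most $L2^{j+2}$, such that
\[
\sum_e2^{\ell(e)/2}+\sum_j|\cP_j|\le CLk
\]
with $C$ absolute, and the following holds. If $2^j\le d(x,y)<2^{j+1}$, there is a walk along the edges through points $x,x',x'',y'',y',y$, in this order, such that:

(a) the parts from $x$ to $x'$ and from $y'$ to $y$ have total length at most $2^{j+2-L}$;

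(b) from $x'$ to $y'$ the edges have length at most $2^{j+2}$ and no label occurs more than twice;

(c) $(x',x''),(y',y'')\in\cP_j$, and all labels from $x''$ to $y''$ exceed $L$.
\end{lm}

\pf Let $N_j=X$ for all sufficiently negative $j$, and let $N_{j+1}$ be a maximal $2^{j+1}$-separated subset of $N_j$. Join each point of $N_j\setminus N_{j+1}$ to a nearest point of $N_{j+1}$ by an edge with label $1$. These $k-1$ edges lead from any $x$ to a point $x'\in N_{j-L}$ by a walk of length at most $2^{j-L+1}$.

Let $G_j$ be the graph on $N_{j-L}$ which joins points at distance at most $2^{j+2}$. For $x,y$ as in the statement, $x'y'$ is an edge of $G_j$. A non-isolated vertex of $G_j$ lying in $N_{j+4}$ has a neighbor outside $N_{j+4}$, and no two such vertices share a neighbor. So $G_j$ has at most $2|N_{j-L}\setminus N_{j+4}|$ non-isolated vertices. These numbers add up to at most $2(L+4)k$.

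While $G_j$ has an edge, choose a non-isolated vertex and let $B_i$ be the ball of radius $i$ around it in the current graph. Let $r\ge0$ be least with $|B_{r+1}|\le2|B_r|$. Add to our family a breadth first search tree of $B_{r+1}$, giving the label $r+2-i$ to the edges between depths $i-1$ and $i$. Then delete $B_r$ from $G_j$. For each vertex $x'$ of the tree put $(x',x'')$ in $\cP_j$, where $x''$ is reached by moving from $x'$ towards the root as long as the labels are at most $L$.

The tree has at most $2|B_r|$ vertices and at most $2^{2-\ell}|B_r|$ edges with label $\ell$, which gives the required count. Both ends of an edge $x'y'$ of $G_j$ lie in the tree built when the first of them is deleted. Walk from $x'$ to the root of this tree and then to $y'$.
\endpf

For a finite set $X\subset\ell_p^M$, let $\cU(X)$ consist of the nonzero differences $x-y$, each multiplied by the power of $2$ which brings its norm into $[1/2,1)$.

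\begin{co}\label{co:two}
Let $p>2$, $0<\eta\le1/2$, and let $X\subset\ell_p^M$ have $k$ points. There are a set $Z$ of at most $\eta k$ coordinates and a set $\cV\ni0$ of at most $Ck\log(1/\eta)$ vectors of norm at most $C\log(1/\eta)$, such that each $u\in\cU(X)$ satisfies $|u-(v-v')|\le\eta$ outside $Z$ for some $v,v'\in\cV$.
\end{co}

\pf Apply Lemma \ref{lm:span}, and let $\cV$ consist of $0$ and the vectors $2^{-j-1}(x'-x'')$ with $(x',x'')\in\cP_j$. Let $z_e$ be the difference of the ends of $e$. The coordinates of $\sum_e2^{\ell(e)/2}|z_e|^p/\|z_e\|_p^p$ add up to at most $CLk$. Hence, outside a set of at most $\eta k$ coordinates,
\[
|z_e|\le(CL/\eta)^{1/p}2^{-\ell(e)/2p}\|z_e\|_p\quad\mbox{for all }e.
\]
By (a)--(c), the error there is at most $C(L/\eta)^{1/p}2^{-L/2p}$. Take $L=\lceil C'\log(1/\eta)\rceil$ with $C'$ large.
\endpf

The following lemma supplies the operator that will carry the correction.

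\begin{lm}\label{lm:pi}
Let $B$ be a real matrix with $N$ columns of Euclidean norm at most $1$, and let $t\ge100$. There are disjoint sets of rows $I,I'$ with $|I|\ge|I'|$, missing at most $tN\log(1+t^2)$ rows, and matrices $U\in\R^{I'\times N}$, $W\in\R^{I\times N}$ with the following properties. Both have norm at most $\sqrt3$ and rows of norm at most $\sqrt{3/t}$, and $\Pi=UW^T$ satisfies
\[
\|\Pi^T(z|_{I'})-z|_I\|_2\le\sqrt3/t\quad\mbox{for every column $z$ of $B$.}
\]
In particular $\|\Pi\|\le3$, and the row and column sums of $(\Pi_{ab}^2)$ are at most $9/t$.
\end{lm}

\pf Let $\beta_i$ be the rows and $G=t^{-2}{\rm Id}+\sum\beta_i\beta_i^T$. As long as some $\beta_i^TG^{-1}\beta_i$ exceeds $1/t$, delete that row and update $G$. This multiplies $\det G$ by less than $1-1/t$. Since always $t^{-2N}\le\det G\le(1+t^{-2})^N$, at most $tN\log(1+t^2)$ rows are deleted.

Theorem \ref{thm:mss}, applied to the remaining vectors $G^{-1/2}\beta_i$, gives a partition $I,I'$ with $|I|\ge|I'|$ and $B_I^TB_I\preceq\frac23G$. Thus $G'=t^{-2}{\rm Id}+B_{I'}^TB_{I'}\succeq G/3$. Take $U=B_{I'}G'^{-1/2}$ and $W=B_IG'^{-1/2}$. The norm bounds follow, and $\Pi^TB_{I'}-B_I=-t^{-2}WG'^{-1/2}$ has norm at most $\sqrt3/t$.
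\endpf

We can now prove the upper bounds.

\begin{thm}\label{thm:main}
For $0<p\le2$ one has $n_p(k,\e)\le Ck/(p\e)$, with $C$ absolute. For $2<p<\infty$ one has $n_p(k,\e)\le K(p)\,k\,\e^{-\alpha}\log^{K(p)}(2/\e)$.
\end{thm}

\pf Approximating by simple functions, we may assume that our set $X$ lies in $\ell_p^M$. Put $\tau=M/k$. We show that, if $\tau$ is larger than a constant, the dimension can be reduced by a fixed proportion while the $p$-th powers of the distances change by a relative error of at most
\begin{equation}\label{eq:step}
C/\tau\quad(p\le2),\qquad C\tau^{-1/\alpha}\log^C\tau\quad(p>2).
\end{equation}
For $p\le2$ all the constants are absolute. Repeat this until $\tau<\tau_0$. As $\tau$ decreases geometrically, the errors add up to a constant multiple of (\ref{eq:step}) at $\tau_0$. Choosing $\tau_0=C/(p\e)$, respectively $\tau_0=K\e^{-\alpha}\log^K(2/\e)$, then gives the theorem.

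\step{The case $p\le2$.} By Schoenberg's theorem \cite{s} there is $\varphi:\R\to\ell_2$ with $\|\varphi(a)-\varphi(b)\|^2=|a-b|^p$. Apply Lemma \ref{lm:span} with $L=3$ to the metric $d(x,y)=\|x-y\|_p^{p/2}$. For an edge $e=(x,y)$ put
\[
a_e=2^{-\ell(e)/4}d(x,y),\qquad v_e(i)=\big(\varphi(x(i))-\varphi(y(i))\big)/a_e.
\]
Then $\sum_{i,e}\|v_e(i)\|^2\le Ck$. So $\sum_e\|v_e(i)\|^2\le C/\tau$ on a set $I$ of at least $M/2$ coordinates, and the vectors $b_{ee'}=(\langle v_e(i),v_{e'}(i)\rangle)_{i\in I}$ satisfy $\sum_{e,e'}\|b_{ee'}\|_2^2\le C|I|/\tau^2$.

The slab $|\langle\chi,b\rangle|\le\delta$ has Gaussian measure at least $\exp(-C\|b\|_2^2/\delta^2)$. Theorems \ref{thm:pc} and \ref{thm:gci} therefore give $\chi\in[-1,1]^I$, with at least $c_0|I|$ coordinates equal to $-1$, such that $|\langle\chi,b_{ee'}\rangle|\le C/\tau$ for all $e,e'$. If $P$ is the walk from $x$ to $y$, then $\sum_{e\in P}a_e\le Cd(x,y)$ and $|x-y|^p=\sum_{e,e'\in P}\pm a_ea_{e'}b_{ee'}$ on $I$. Hence multiplying each coordinate $i\in I$ by $(1+\chi_i)^{1/p}$ gives (\ref{eq:step}).

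\step{The case $p>2$.} In the rest of the proof $A\lesssim B$ means $A\le CB\log^C\tau$.

\step{Step 1: the map.} Put
\[
\kappa=\frac{p-2}{2p-2},\quad m_0=\Big\lceil\frac2\kappa\log\tau\Big\rceil,\quad
\eta_m=2^{-(2p+1)m/\kappa},\quad t=\Big\lfloor\frac\tau{\log^3\tau}\Big\rfloor.
\]
For $m\ge m_0$ let $Z_m,\cV_m$ be given by Corollary \ref{co:two} with $\eta=\eta_m$. Write $\cV=\cV_{m_0}$ and $N=|\cV|\le Ck\log\tau$. For $v\in\cV_m$ let $\bar v=v\one_{\{|v|>\eta_m\}}$. Its support has size at most $2^{Cm}$. So, with a larger $C$, all but $2^{-m}k$ coordinates lie in at most $2^{Cm}$ of these supports.

Set aside these exceptional coordinates and the sets $Z_m$, for all $m\ge m_0$. Also set aside the coordinates where $\sum_{v\in\cV}|v|^p$ exceeds ten times its average. In all, these are at most $k+M/10$ coordinates. On the others apply Lemma \ref{lm:pi} to the vectors $J(v)$, $v\in\cV$, rescaled using $\|J(v)\|_2\le\|v\|_p^{p-1}\lesssim1$. We get $I,I',\Pi$ with $|I|\ge M/4$ and
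\begin{equation}\label{eq:basic}
\sum_{v\in\cV}|v|^p\lesssim\frac1\tau\ \mbox{ on }I\cup I',\qquad
\|\Pi^TJ(v)-J(v)\|_{\ell_2(I)}\lesssim\frac1\tau\quad(v\in\cV).
\end{equation}
We omit obvious restrictions to $I$ or $I'$ from the notation.

For $\chi\in[-1,1]^I$, let $Su$ equal $(1+\chi)^{1/p}u$ on $I$, $u-\Pi(\chi u)$ on $I'$, and $u$ elsewhere. This map is linear. Define
\[
\Lambda(u)=|u|^p-p\,u\,\Pi^TJ(u)\in\R^I.
\]
If $\|u\|_p\le1$ and $\|\Pi(\chi u)\|_p\le1$, Taylor's formula and H\"older's inequality give
\[
\big|\|Su\|_p^p-\|u\|_p^p-\langle\chi,\Lambda(u)\rangle\big|\le C\|\Pi(\chi u)\|_p^2.
\]
It is thus enough to find $\chi$, with at least $c_0|I|$ coordinates equal to $-1$, such that
\begin{equation}\label{eq:goal}
|\langle\chi,\Lambda(u)\rangle|\lesssim\tau^{-1/\alpha},\qquad
\|\Pi(\chi u)\|_p\lesssim\tau^{-1/2}\qquad(u\in\cU(X)).
\end{equation}

From now on all vectors are restricted to $I\cup I'$. Note that if $\|u\|_p,\|u'\|_p\le A$, $A\ge1$, and $\|u-u'\|_\infty\le\eta\le1$, then
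\begin{equation}\label{eq:holder}
\|\Lambda(u)-\Lambda(u')\|_2\le CA^p\eta^\kappa.
\end{equation}
Indeed, $\Lambda(u)=u\,(J(u)-p\Pi^TJ(u))$, and interpolation between $\ell_{p/(p-1)}$ and $\ell_\infty$ gives $\|J(u)-J(u')\|_2\le CA^{p-1}\eta^\kappa$.

\step{Step 2: the cancellation.} We construct a subspace $V\subset\R^I$ of dimension at most $(3t+1)N\le c_0|I|$ such that, in the Euclidean distance,
\begin{equation}\label{eq:dist}
\dist(\Lambda(v-v'),V)\lesssim\tau^{-1/\alpha}\qquad(v,v'\in\cV).
\end{equation}
Let $\sigma=\min\{2,p/2\}$, so that $1/\alpha=1/2+\sigma/p$. Put $\mu=\max\{|v|,|v'|\}$ and
\begin{gather*}
R=|v-v'|^p-|v|^p-|v'|^p+pvJ(v')+pv'J(v),\\
\rho=J(v-v')+J(v'),\qquad\rho'=J(v'-v)+J(v).
\end{gather*}
By Taylor's formula, $|R|\le C|vv'|^\sigma\mu^{p-2\sigma}$ and $|\rho|\le C|v|\mu^{p-2}\le C|v|^{\sigma-1}\mu^{p-\sigma}$. By (\ref{eq:basic}), the terms $vJ(v')$ and $v'J(v)$ cancel in $\Lambda(v-v')$. That is, up to a vector of Euclidean norm $\lesssim1/\tau$,
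\[
\Lambda(v-v')=|v|^p+|v'|^p+R-pv\,\Pi^T\rho-pv'\,\Pi^T\rho'.
\]

For each $v$, put $|v|^p$ in $V$. Also put in $V$ the vectors $R$ belonging to the $t$ choices of $v'$ (or all of them, if there are fewer) with the largest $\|vv'\|_p$. Since $\sum_{v'}\|vv'\|_p^p\lesssim1/\tau$, every other $v'$ has $\|vv'\|_p^p\lesssim\tau^{-2}$. Also $\|\mu\|_{2p}^{2p}\lesssim1/\tau$. For such $v'$, H\"older's inequality gives
\[
\|R\|_2^2\le C\big(\|vv'\|_p^p\big)^{2\sigma/p}\big(\|\mu\|_{2p}^{2p}\big)^{1-2\sigma/p}\lesssim\tau^{-1-2\sigma/p}.
\]

Next write $\rho=|v|^{\sigma-1}\zeta$, where $\|\zeta\|_2\le C\|\mu^{p-\sigma}\|_2\lesssim\tau^{-1/2+\sigma/p}$. If $D_z$ denotes multiplication by $z$, then
\[
v\,\Pi^T\rho=(D_vW)(D_{|v|^{\sigma-1}}U)^T\zeta.
\]
Let $0<a\le1$. The rows of $D_{|v|^a}W$ on which $|v|\le\tau^{-2/p}$ form a matrix of norm at most $C\tau^{-2a/p}$. The other rows have squared Hilbert--Schmidt norm at most $(3/t)\tau^{2-4a/p}\|v\|_p^p\lesssim t\,\tau^{-4a/p}$. So $D_{|v|^a}W$ is at distance $\lesssim\tau^{-2a/p}$, in the operator norm, from a matrix of rank at most $t$. The same holds for $U$. The product above is therefore at distance $\lesssim\tau^{-2\sigma/p}$ from an operator of rank at most $2t$ which depends only on $v$. Add its range to $V$. Then $\dist(v\,\Pi^T\rho,V)\lesssim\tau^{-1/2-\sigma/p}$, and (\ref{eq:dist}) follows.

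\step{Step 3: approximating the differences.} A union bound over all pairs would cost a power of $\log k$. We avoid it by chaining. Write $[u]_\eta={\rm sgn}(u)(|u|-\eta)_+$. Call $v,v'\in\cV_m$ {\em neighbors} if one of them is $0$, or the supports of $\bar v,\bar v'$ meet, or $|\Pi_{ab}|>\eta_m$ for some $a$ in one of these supports and $b$ in the other. Let $\cF_m$ consist of those vectors $[\bar v-\bar v']_{3\eta_m}$, with $v,v'$ neighbors, that have $\ell_p$ norm at most $1$. A row or column of $\Pi$ has at most $\eta_m^{-2}$ entries of modulus above $\eta_m$. With the bounds on supports in Step 1, this gives $|\cF_m|\le k2^{Cm}$.

Let $u\in\cU(X)$ and take $v,v'\in\cV_m$ as in Corollary \ref{co:two}. We can write $[\bar v-\bar v']_{3\eta_m}=w_m+w_m'$ with $w_m,w_m'\in\cF_m$: take $w_m'=0$ if $v,v'$ are neighbors, and separate the two supports otherwise. Then $w_m,w_m'$ have disjoint supports, the entries of $\Pi$ between these supports have modulus at most $\eta_m$, and
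\[
|w_m+w_m'|\le|u|,\qquad\|u-w_m-w_m'\|_\infty\le6\eta_m.
\]

For $m\ge m_0$ define
\[
\Delta_m(u)=[u]_{2^{-m}}-[u]_{2^{1-m}},\qquad
\Lambda_m(u)=\Lambda([u]_{2^{-m}})-\Lambda([u]_{2^{1-m}}),
\]
omitting the subtracted terms when $m=m_0$. These add up to $u$ and $\Lambda(u)$. We claim that
\begin{equation}\label{eq:split}
\begin{split}
\|\Delta_m(u)-\Delta_m(w_m)-\Delta_m(w_m')\|_1&\le C2^{-m},\\
\|\Lambda_m(u)-\Lambda_m(w_m)-\Lambda_m(w_m')\|_1&\le C2^{-m}.
\end{split}
\end{equation}
All these vectors are supported in $\{|u|>2^{-m}\}$, a set of size $n_m\le2^{mp}$. So, by (\ref{eq:holder}), replacing $u$ with $w_m+w_m'$ costs at most $C2^{mp}\eta_m^\kappa$. The map $\Delta_m$ is additive on disjoint vectors, and the cross terms in $\Lambda_m$ have $\ell_1$ norm at most $C2^{2mp}\eta_m$. This proves (\ref{eq:split}).

\step{Step 4: the choice of $\chi$.} Let $g$ be a standard Gaussian vector in $H=V^\perp\subset\R^I$, and let $q\in\{2,p,2p\}$. For a fixed $y$, the $a$-th coordinate of $\Pi(gy)$ has variance at most $\sum_b\Pi_{ab}^2y(b)^2$. The matrix $(\Pi_{ab}^2)$ has norm at most $9/t$ on $\ell_{q/2}$, so $\E\|\Pi(gy)\|_q\le Ct^{-1/2}\|y\|_q$. The Lipschitz constant of the seminorm $g\mapsto\|\Pi(gy)\|_q$ on $H$ is at most twice its mean, and also at most $3\|y\|_\infty$.

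For each $m\ge m_0$, $w\in\cF_m$ and $q$, with $y=\Delta_m(w)$, impose on $\chi\in H$ the conditions
\begin{align}
|\langle\chi,\Lambda_m(w)\rangle|&\le m\,\dist(\Lambda_m(w),V),\label{eq:c1}\\
\|\Pi(\chi y)\|_q&\le Ct^{-1/2}\|y\|_q+Cm\min\{t^{-1/2}\|y\|_q,\|y\|_\infty\}.\label{eq:c2}
\end{align}
By Gaussian concentration, each defines a symmetric convex set of measure at least $1-2e^{-m^2/2}$. By Theorem \ref{thm:gci} their intersection has measure at least $e^{-Ck}\ge e^{-c_0|I|}$. Let $\chi$ be given by Theorem \ref{thm:pc}.

We verify (\ref{eq:goal}). As $|\chi|\le1$, the errors in (\ref{eq:split}) contribute at most $C2^{-m_0}\le C/\tau$ to either quantity. By (\ref{eq:holder}) and (\ref{eq:dist}), the right side of (\ref{eq:c1}) is $\lesssim\tau^{-1/\alpha}$ for $m=m_0$, and at most $Cm2^{-\kappa m}$ for $m>m_0$. Summation gives the first estimate.

In the second, the terms with $m=m_0$ are $\lesssim\tau^{-1/2}$ by (\ref{eq:c2}) with $q=p$. For $m>m_0$ let $h_m=\sqrt t\,\Pi\big(\chi(\Delta_m(w_m)+\Delta_m(w_m'))\big)$. By (\ref{eq:c2}), for $q=2$ and $q=2p$,
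\[
\sum_{m>m_0}2^{m(q-p)}\|h_m\|_q^q\le C\sum_{m>m_0}2^{-mp}\big(n_m+(m\sqrt t)^q\big)\le C.
\]
We finish as in real interpolation. The vector $Q=\sum_m(2^{m(2-p)}|h_m|^2+2^{mp}|h_m|^{2p})$ satisfies $\|Q\|_1\le C$ and
\[
|h_m|\le\min\{Q^{1/2}2^{m(p-2)/2},\,Q^{1/2p}2^{-m/2}\}.
\]
Splitting the sum, in each coordinate, at $2^{-m}=Q^{1/p}$ gives $\sum_m|h_m|\le CQ^{1/p}$. Hence $\|\sum_mh_m\|_p\le C$, as required.
\endpf

\section{The lower bounds}

Let $p\ne2$. In this section $X\ni0$ is a finite set of functions on a finite set with a measure $\nu$. The map $f=(f_1,\dots,f_n):X\to\ell_p^n$ satisfies $f(0)=0$ and
\[
\|x-y\|_p^p\le\|f(x)-f(y)\|_p^p\le(1+\e)\|x-y\|_p^p.
\]
This normalization changes $\e$ only by a factor depending on $p$. We shall repeatedly use the fact that $f$ changes a sum $\sum\lambda_{xy}\|x-y\|_p^p$ by at most $\e\sum|\lambda_{xy}|\|x-y\|_p^p$.

The first lemma is a stable form of the classical equality case of Clarkson's inequality.

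\begin{lm}\label{lm:cross}
Let $o,o\pm u,o\pm v\in X$. Put $a=f(o+u)-f(o)$, $a'=f(o-u)-f(o)$ and $b=f(o+v)-f(o)$.

(a) If $|u|=\one_A$ and $|v|=\one_B$, then
\[
\sum_{j:\,a_jb_j>0}\min\{|a_j|,|b_j|\}^p\le C\big(\nu(A\cap B)+\e\nu(A\cup B)\big).
\]
For $p>2$ the same bound holds for $\sum_j\min\{|a_j|,|b_j|\}^2\max\{|a_j|,|b_j|\}^{p-2}$.

(b) For $p>2$ and any $u$, $\ \sum_j(a_j+a_j')^2\max\{|a_j|,|a_j'|\}^{p-2}\le C\e\|u\|_p^p$.
\end{lm}

\pf We prove scalar inequalities and sum them over the coordinates. For $p\le1$, the number $|a|^p+|b|^p-|a-b|^p$ is nonnegative, and is at least $\min\{|a|,|b|\}^p$ if $ab>0$. This gives (a). For $p>1$,
\[
M(a,a'):=2^{p-1}(|a|^p+|a'|^p)-|a-a'|^p\ge c(a+a')^2\max\{|a|,|a'|\}^{p-2},
\]
since $M(1,\cdot)$ vanishes only at $-1$, where its second derivative is positive. This gives (b).

Define $b'$ in the same way as $a'$. Let $\psi(t)=|a-t|^p+|a'-t|^p-|a|^p-|a'|^p$ and
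\[
S={\rm sgn}(p-2)\big(\psi(b)+\psi(b')-2|b|^p-2|b'|^p\big).
\]
This is symmetric in the pairs $(a,a')$ and $(b,b')$. Suppose that $1=\max\{|a|,|a'|\}\ge\beta=\max\{|b|,|b'|\}$. We claim that
\begin{equation}\label{eq:scalar}
S+C\big(M(a,a')+M(b,b')\big)\ge c\beta^{\min\{p,2\}}.
\end{equation}
If $|a+a'|\le1/2$, then $|\psi'(0)|\le C|a+a'|$ and $c\le\psi''\le C$ on $[-1/4,1/4]$. So $ct^2-CM(a,a')\le\psi(t)\le Ct^2+CM(a,a')$ there, which gives (\ref{eq:scalar}) for $\beta$ below some $\beta_0>0$. On the compact set where $|a+a'|\ge1/2$ or $\beta\ge\beta_0$, the two $M$'s vanish together only if $a'=-a$ and $b'=-b\ne0$. At such points $S>0$ by the strict Clarkson inequality. So (\ref{eq:scalar}) holds on this set too if $C$ is large.

For the original points the $M$'s vanish and $S$ has integral $2|2^p-4|\nu(A\cap B)$. By homogeneity, (a) follows.
\endpf

Call the functions $\lambda\one_A+\lambda'\one_{A'}$, $\lambda,\lambda'\in\{-1,0,1,2\}$, the {\em test points} of a splitting $D=A\sqcup A'$. For a coordinate $j$ and a sign put $z_A=(\pm f_j(\one_A))_+$. If $X$ contains the test points, Lemma \ref{lm:cross}(a) at $o=0$, and at $o=\one_A$ with $u=-\one_A$ and $v=\one_{A'}$, gives
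\begin{equation}\label{eq:test}
\sum_{j,\pm}\big(\min\{z_A,z_{A'}\}^p+(z_A-z_D)_+^p\big)\le C\e\nu(D).
\end{equation}
Iterating this forces different blocks to use different coordinates.

\begin{lm}\label{lm:tree}
Let $p\ge1$ and $N=2^h\ge2$, and let $B_1,\dots,B_N$ be disjoint sets of measure $1$. Suppose that $X$ contains the test points of the splitting of each dyadic union of the $B_i$ into its halves. Then there are sets $I_i\subset\{1,\dots,n\}$, with no coordinate in more than two of them, such that $\delta_i=\sum_{j\notin I_i}|f_j(\one_{B_i})|^p$ satisfies $\sum_i\delta_i\le C\e h^pN$.
\end{lm}

\pf Fix $j$ and a sign. For a dyadic splitting $D=A\sqcup A'$ let $e_D$ be the largest of $\min\{z_A,z_{A'}\}$, $z_A-z_D$ and $z_{A'}-z_D$. Then
\[
z_A^p+z_{A'}^p\le(z_D+e_D)^p+e_D^p\le(1+1/h)z_D^p+Ch^{p-1}e_D^p.
\]
So $\sum_{B_i\subset A}z_{B_i}^p\le3z_A^p+Ch^{p-1}\sum_{D\subset A}e_D^p$ for every dyadic union $A$.

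Descend from the whole space, always into a half with the larger $z$, and put $j$ in $I_i$ for the block $B_i$ reached. A half $A$ of $D$ that was left behind has $z_A\le e_D$. Hence the sum of $z^p$ over the other blocks is at most $Ch^{p-1}\sum_De_D^p$. Now sum over $j$ and the sign, and use (\ref{eq:test}).
\endpf

Rows and columns were used in \cite{oa} for isometric embeddings. Here is a quantitative version.

\begin{lm}\label{lm:rows}
Let $B$ be an $m\times m$ array of points of measure $m^{-2}$. Suppose that $X$ contains the test points of $B=A\sqcup(B\setminus A)$ for every row and column $A$. If $\e m\le c$, then $\sum_j(|f_j(\one_B)|^p-C/m^2)_+\le1/4$.
\end{lm}

\pf Regard $\mu_A=z_A^p$ as a vector in $\ell_1^{2n}$. For rows or columns $A,A'$, Lemma \ref{lm:cross} gives $\|\min\{\mu_A,\mu_{A'}\}\|_1\le C(\nu(A\cap A')+\e/m)$. Let $r$ and $r'$ be the maxima of $\mu_A$ over the rows and over the columns. It follows that $\|r\|_1\ge1-C\e m$, and that $\min\{r,r'\}\le C/m^2$ in every coordinate.

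Since $\mu_A\le1.01\mu_B+C(z_A-z_B)_+^p$, (\ref{eq:test}) gives $\|(r-\mu_B)_+\|_1\le0.02+C\e m$. Therefore
\[
\|(\mu_B-r)_+\|_1=\|\mu_B\|_1-\|r\|_1+\|(r-\mu_B)_+\|_1\le1/8.
\]
The same holds for $r'$, and the lemma follows.
\endpf

For $p>4$ we need a finer example. It shows that, unlike the linear term cancelled in Step 2 above, the quadratic term in the expansion of $|v-v'|^p$ cannot be corrected.

\begin{pr}\label{pr:four}
Let $p>4$ and let $b$ be a power of $2$ with $b^{2/p}\ge4$ and $b^{1-1/\alpha}\ge4$. Let $s\ge s_0(p,b)$ be an integer, $T=b^s$, and let $N\ge T$ be a power of $2$. There is a set $X$ of at most $C(p,b)2^sN$ points such that $\e\log^pN\le4^{-s}T^{-1/\alpha}$ implies $n\ge cNT$.
\end{pr}

\pf In this proof constants may depend on $b$, and $\lesssim$ and $\widetilde O$ hide factors $Cs^C$.

\step{Step 1: the set.} Let $\Omega=\{1,\dots,b\}^s$, let $H$ be a $b\times b$ Hadamard matrix, and let ${\bf H}=H^{\otimes s}$. For a small absolute constant $c_1$ there is a positive probability vector $w$ on $\Omega$ with the following property:
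\begin{equation}\label{eq:generic}
\begin{gathered}
\mbox{$w$ has Euclidean distance at least $c_1/(2\sqrt T)$ from every subspace}\\
\mbox{spanned by at most $c_1T$ coordinate vectors and $c_1T$ rows of $\bf H$.}
\end{gathered}
\end{equation}
Indeed, there are at most $4^T$ such subspaces. With $C$ absolute, the points of $[1,2]^\Omega$ within $c_1\sqrt T$ of a given one are covered by $(C/c_1)^{2c_1T}$ balls of radius $2c_1\sqrt T$, each of volume at most $(Cc_1)^T$. So some point of the cube is not covered, and we normalize it.

The measure space consists of $N$ blocks $B_i$, each a copy of $(\Omega,w)$, arranged in groups of $T$ blocks. In a block let $A_{l,m}=\{\omega:\omega_l=m\}$. Put $r=T^{-1/p}$ and $R=\lceil p\rceil$. For $\theta\in\Omega$ and $\xi\in\{\pm1\}^s$ let
\[
S(\omega)=\{l:H(\theta_l,\omega_l)=\xi_l\},\qquad Q(\omega)=1+|S(\omega)|.
\]
The set $X$ consists of:
\begin{itemize}
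\item the test points of Lemma \ref{lm:tree};
\item for each block and each $l\le s$, the grid of functions $\sum_m\lambda_m\one_{A_{l,m}}$ with integers $|\lambda_m|\le R+1$;
\item for each group and each $\theta,\xi$, the functions $\pm y,\pm2y$, where $y=r/Q$ on every block of the group and $y=0$ elsewhere.
\end{itemize}
Note that $\|y\|_p^p\le Tr^p=1$. Let $I_i,\delta_i$ be given by Lemma \ref{lm:tree}. Fix a block $B=B_i$ and a pair $\theta,\xi$, and let $y$ be the corresponding function for the group of $B$.

\step{Step 2: each coordinate is nearly a point evaluation on the grids.} Call a grid point {\em inner} if all $|\lambda_m|\le R$, and put $z_j=f_j(\one_B)$. We claim that there are $\omega^j\in\Omega$ such that
\begin{equation}\label{eq:rigid}
h_j=\max_{u\ {\rm inner}}|f_j(u)-z_ju(\omega^j)|,\quad\pi_j=h_j^2(|z_j|+h_j)^{p-2}
\quad\mbox{satisfy}\quad\sum_j\pi_j\lesssim\e.
\end{equation}
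Fix $l$ and $j$. Let $a$ be the largest modulus of an increment of $f_j$ along an edge of the $l$-th inner grid, attained in direction $m$, and put $\omega^j_l=m$. We may assume $a>0$. Add up the $j$-th terms of the sums in Lemma \ref{lm:cross} (those for $p>2$) over all pairs of inner edges with a common end, and write the result as $\eta^2a^{p-2}$. The sum of these quantities over $j$ is at most $C\e$.

Suppose that $\eta\le ca$, and consider an edge whose increment has modulus at least $a/2$. The perpendicular edges meeting it have increments $O(\eta)$, and the adjacent collinear edges have the same increment as it does up to $O(\eta)$. Going around a square, so do the adjacent parallel edges. This propagates through the grid and gives $f_j(u)=z_j\lambda_m+O(\eta)$. If $\eta>ca$ this estimate is trivial. Since $z_j$ and the error are both $O(a)$, (\ref{eq:rigid}) follows.

Similarly, with $\beta$ ranging over $\{\pm1,\pm2\}$, put
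\[
v_j=f_j(y),\quad Y_j=\max_\beta|f_j(\beta y)|,\quad
\kappa_j=\max_\beta|f_j(\beta y)-\beta v_j|,\quad\pi_j'=\kappa_j^2Y_j^{p-2}.
\]
Then $\sum_jY_j^p\le C$, and the same propagation along $-2y,\dots,2y$ gives $\sum_j\pi_j'\le C\e$.

\step{Step 3: a combination of distances.} Let $\Gamma(a,t)=|a-t|^p-|a|^p-|t|^p$. Below, $\lambda$ ranges over $\{\pm1,\dots,\pm R\}$, and $q$ over the even integers with $2\le q<p$. Taylor polynomials are taken at $t=0$ and contain all terms of degree less than $p$.

The Taylor polynomial of $\sum_\lambda\Gamma(\lambda,t)$ is $\sum_qd_qt^q$, with all $d_q>0$. Solving a Vandermonde system, choose $\mu_\lambda=-\mu_{-\lambda}$ so that the Taylor polynomial of $\sum_\lambda\mu_\lambda\Gamma(\lambda,t)$ is $-\sum_q\frac q{q-1}d_qt^{q-1}$. Let $\cal A$ consist of $B$ and the sets $A_{l,m}$ with $H(\theta_l,m)=\xi_l$. Thus $\omega$ lies in $Q(\omega)$ members of $\cal A$. Put $\rho_{\pm1}=1$ and $\rho_{\pm2}=-2^{-p}$, and for $\phi:X\to\R$ let
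\[
F(\phi)=\sum_{\beta,\lambda}\rho_\beta\Big(\sum_{A\in\cal A}\Gamma\big(\phi(\lambda\one_A),\phi(\beta y)\big)
+r\beta\mu_\lambda\,\Gamma\big(\phi(\lambda\one_B),\phi(\beta y)\big)\Big).
\]
Suppose that $\phi$ is the evaluation at $\omega\in B$ on the grids, and write $t_\beta=\phi(\beta y)$ and $Q=Q(\omega)$. Then the Taylor polynomial of $F$ is
\begin{equation}\label{eq:poly}
\sum_\beta\rho_\beta\sum_qd_q\Big(Qt_\beta^q-\frac q{q-1}r\beta t_\beta^{q-1}\Big).
\end{equation}
All its partial derivatives vanish at $t_\beta=\beta r/Q$. On the line $t_\beta=\beta v$ it equals
\[
W_Q(v)=\sum_q2(1-2^{q-p})d_q\Big(Qv^q-\frac q{q-1}rv^{q-1}\Big).
\]
Every summand is minimal at $v=r/Q$. So, with $W_Q^*=W_Q(r/Q)$ and a constant $c_p>0$,
\begin{equation}\label{eq:W}
W_Q(v)\ge W_Q^*+c_p(v-r/Q)^2,\qquad W_Q^*=-c_pr^2/Q+O(r^4).
\end{equation}
The value of $F$ on the evaluation at a point of the measure space is $0$ outside $B$, and is $W_{Q(\omega)}^*+\widetilde O(r^p)$ in $B$. As $F$ is a combination of $p$-th powers of distances,
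\begin{equation}\label{eq:sumF}
\sum_jF(f_j)=\sum_\omega w(\omega)W_{Q(\omega)}^*+\widetilde O(\e+r^p).
\end{equation}

\step{Step 4: two lower bounds for $F(f_j)$.} We drop the index $j$ where possible. The first bound is
\begin{equation}\label{eq:low1}
F(f_j)\ge-\widetilde O(|z|^p+\pi+\pi').
\end{equation}
Let $a$ be the maximum of $|f_j(\lambda\one_A)|$ over $\lambda$ and $A\in\cal A$, so that $a^p\le C(|z|^p+\pi)$. Since $|F|\lesssim a^p+Y^p$, we may assume that $a\le Y$ and $\kappa\le Y/2$. Then $|v|\ge Y/4$, and for $|x|\le a$
\[
\Gamma(x,f_j(\beta y))=-pJ(\beta v)x+\binom p2|\beta v|^{p-2}x^2+O(\kappa Y^{p-2}a+Y^{p-3}a^3).
\]
The sums of $\rho_\beta J(\beta)$ and of $\rho_\beta\beta J(\beta)$ vanish, while $\sum\rho_\beta|\beta|^{p-2}=3/2$. Hence
\[
F\ge cY^{p-2}a^2-\widetilde O(\kappa Y^{p-2}a+Y^{p-3}a^3)\ge-\widetilde O(\pi'+a^p)
\]
by Young's inequality. This proves (\ref{eq:low1}).

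For the second bound put $h_{0,\lambda}=f_j(\lambda\one_B)-\lambda z$ and $h_{l,\lambda}=f_j(\lambda\one_{A_{l,m}})-\lambda z$, where $m=\omega_l^j$. These numbers do not depend on $\theta,\xi$. For $S\subset\{1,\dots,s\}$ and $Q=1+|S|$ let
\[
L_j(S)=|z|^pW_Q^*+J(z)\sum_\lambda\Big(g_{Q,\lambda}h_{0,\lambda}+g_{Q,\lambda}'\sum_{l\in S}h_{l,\lambda}\Big).
\]
The coefficients $g_{Q,\lambda},g_{Q,\lambda}'$ are specified below. They are bounded and independent of $j,\theta,\xi$. We claim that
\begin{equation}\label{eq:low2}
F(f_j)\ge L_j(S(\omega^j))-\widetilde O(\pi+Y^p+r^{2-p}\pi').
\end{equation}
If $h\ge|z|/2$ or $Y\ge|z|$, both $F$ and $L_j$ are $\widetilde O(\pi+Y^p)$. Otherwise we may assume by homogeneity that $z=1$. Omit the sets $A$ not containing $\omega^j$, and replace each remaining $\Gamma$ by its Taylor polynomial in the second variable. This costs $\widetilde O(h^p+Y^p)$.

What is left is a function of the $h_{l,\lambda}$ and of the $t_\beta=f_j(\beta y)$, whose second derivatives are $\widetilde O(1)$. It equals (\ref{eq:poly}) when all $h_{l,\lambda}=0$. At the point $h_{l,\lambda}=0$, $t_\beta=\beta r/Q$, its derivatives in the $t_\beta$ vanish. Its derivatives there in $h_{0,\lambda}$ and in $h_{l,\lambda}$, $l\in S(\omega^j)$, are by definition $g_{Q,\lambda}$ and $g_{Q,\lambda}'$. Put $\Delta=|v-r/Q|$, expand around the point $h_{l,\lambda}=0$, $t_\beta=\beta v$, and use (\ref{eq:W}). The function is then seen to be at least
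\[
L_j+c_p\Delta^2-\widetilde O\big((h+\kappa)(h+\kappa+\Delta)\big)\ge L_j+c_p\Delta^2/2-\widetilde O(h^2+\kappa^2).
\]
Let $\delta=1/(Cs^C)$ with $C$ large. If $Y\ge\delta r$, then $\kappa^2\lesssim r^{2-p}\pi'$. If $Y<\delta r$, then $\kappa\le3\delta r$ and $\Delta\ge r/(2s+2)$, so the term $c_p\Delta^2/2$ absorbs $\widetilde O(\kappa^2)$. This proves (\ref{eq:low2}).

\step{Step 5: counting coordinates.} Put
\[
G_{\theta,\xi}=\sum_{j\in I_i}L_j(S(\omega^j))-\sum_\omega w(\omega)W_{Q(\omega)}^*.
\]
In (\ref{eq:sumF}) use (\ref{eq:low2}) for $j\in I_i$ and (\ref{eq:low1}) for the other $j$. This gives the one-sided bound
\[
G_{\theta,\xi}\lesssim E_{i,\theta,\xi}:=\e+r^p+\delta_i+\sum_{j\in I_i}(Y_j^p+r^{2-p}\pi_j').
\]
Summed over the $T=r^{-p}$ blocks of a group, the last term is at most $C(1+r^{2-p}\e)$. So, for each $\theta,\xi$, the average of $E_{i,\theta,\xi}$ over $i$ is at most
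\begin{equation}\label{eq:avg}
C(\e\log^pN+1/T)\le C4^{-s}T^{-1/\alpha}.
\end{equation}

To get a two-sided bound, note that $S(\omega)$ runs through all subsets of $\{1,\dots,s\}$ as $\xi$ varies. So $\sum_\xi G_{\theta,\xi}$ is a combination, with coefficients $O(2^s)$, of the numbers
\[
\sum_{j\in I_i}|z_j|^p-1\qquad\mbox{and}\qquad\sum_{j\in I_i}J(z_j)h_{l,\lambda}(j)\quad(0\le l\le s).
\]
Each of them is $\widetilde O(\e+\delta_i)$. This is clear for the first. For the others, sum over all $j$ the expansion
\[
\sum_m|f_j(\lambda\one_{A_{l,m}})|^p=|\lambda z_j|^p+pJ(\lambda)J(z_j)h_{l,\lambda}(j)+O(\pi_j),
\]
or its analogue for $\lambda\one_B$ if $l=0$. The left side and the first term on the right both sum to $|\lambda|^p+O(\e)$. The coordinates outside $I_i$ contribute $\widetilde O(\e+\delta_i)$ to the middle term, since $|J(z_j)|h_j\le C(|z_j|^p+\pi_j)$. As $|G|=2G_+-G$, we conclude that
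\begin{equation}\label{eq:abs}
\sum_\xi|G_{\theta,\xi}|\lesssim\sum_\xi E_{i,\theta,\xi}.
\end{equation}

Finally, $\prod_l\xi_l=(-1)^{s-|S(\omega)|}{\bf H}(\theta,\omega)$ for every $\omega$. Hence
\[
\sum_\xi\Big(\prod_l\xi_l\Big)G_{\theta,\xi}=\big({\bf H}(x_i-Dw)\big)(\theta),
\]
where $x_i\in\R^\Omega$ and $D\in\R$ are independent of $\theta$ and are given by
\[
x_i(\omega)=\sum_{j\in I_i:\,\omega^j=\omega}\ \sum_S(-1)^{s-|S|}L_j(S),\qquad
D=\sum_S(-1)^{s-|S|}W_{1+|S|}^*.
\]
Since $\sum_m(-1)^m\binom sm\frac1{m+1}=\frac1{s+1}$ and $r^2\le4^{-s}$, (\ref{eq:W}) gives $|D|\ge cr^2/s$.

By (\ref{eq:avg}), (\ref{eq:abs}) and Markov's inequality, for at least half of the blocks all but $c_1T$ entries of ${\bf H}(x_i-Dw)$ are $\widetilde O(2^{-s}T^{-1/\alpha})$. The matrix $T^{-1/2}{\bf H}$ is orthogonal. So, for such a block, $x_i-Dw$ is at Euclidean distance $\widetilde O(2^{-s}T^{-1/\alpha})$ from the span of at most $c_1T$ rows of $\bf H$. The vector $x_i$ has at most $|I_i|$ nonzero entries. If $|I_i|\le c_1T$, then (\ref{eq:generic}) yields
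\[
T^{-1/\alpha}=r^2T^{-1/2}\lesssim2^{-s}T^{-1/\alpha},
\]
which is false for large $s$. Thus $2n\ge\sum_i|I_i|\ge c_1NT/2$.
\endpf

\begin{thm}\label{thm:lower}
Let $0<p<\infty$, $p\ne2$, $k\ge2$ and $0<\e\le1$.

(i) If $p<1$, or if $\e\le c(\log k)^{-p}$, then $n_p(k,\e)\ge c\min\{k/\e,k^2\}$.

(ii) If $p>4$ and $0<\gamma<\alpha$, there are $c,A>0$, depending on $p$ and $\gamma$, such that $n_p(k,\e)\ge ck/\e^\gamma$ whenever $k^{-1/\alpha}\le\e\le(\log k)^{-A}$.
\end{thm}

\pf We may assume that $k$ is large.

(i) Suppose first that $\e$ is smaller than a suitable constant. Take $N$ disjoint blocks as in Lemma \ref{lm:rows}, with $m=\lfloor c\min\{1/\e,k\}\rfloor$, where $N\ge2$ is the largest power of $2$ with $CNm\le k$. For $p\ge1$ let $X$ consist of the points required in Lemmas \ref{lm:tree} and \ref{lm:rows}. Then $\sum\delta_i\le N/4$ and
\[
1\le\|f(\one_{B_i})\|_p^p\le C|I_i|/m^2+1/4+\delta_i.
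\]
Summing over $i$ gives $n\ge cNm^2\ge ckm$.

For $p<1$ we replace Lemma \ref{lm:tree} by putting the blocks in series. Translate the test points of $B_i$ by $o_i=\one_{B_1\cup\dots\cup B_{i-1}}$, and apply Lemma \ref{lm:rows} to $x\mapsto f(o_i+x)-f(o_i)$. Let $a_i=f(o_{i+1})-f(o_i)$. Put $j$ in $I_i$ for one $i$ maximizing $|a_i(j)|$, and define $\delta_i$ using $a_i$. In each coordinate,
\begin{equation}\label{eq:series}
\Big|\sum_ia_i\Big|^p\le\big(\max_i|a_i|^p\big)^{1-p}\Big(\sum_i|a_i|^p\Big)^p
\le(1-p)\max_i|a_i|^p+p\sum_i|a_i|^p.
\end{equation}
The left side sums to at least $N$, and $\sum_i\|a_i\|_p^p\le(1+\e)N$. So $\sum\delta_i\le\e N/(1-p)\le N/4$, and we finish as before.

There remains the case $p<1$, $c\le\e\le1$. Use only the points $o_1,\dots,o_{N+1}$, with $N=k-1$. The first inequality in (\ref{eq:series}) and H\"older's inequality give $N\le2n^{1-p}N^p$, so $n\ge ck$.

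(ii) Fix $\gamma<\gamma'<\alpha$. In Proposition \ref{pr:four} let $T=b^s$ be the largest power of $b$ not exceeding $\e^{-\gamma'}$, and let $N$ be the largest power of $2$ with $C(p,b)2^sN\le k$. If $b$ and $A$ are large, then $4^s$ and $\log^pk$ are bounded by as small a power of $1/\e$ as we wish. Since $k\ge\e^{-\alpha}$ and $\gamma'<\alpha$, the hypotheses of the proposition hold for large $k$. It gives $n\ge ckT/2^s\ge ck/\e^\gamma$.
\endpf

\end{document}
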